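\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=(\roman*),itemsep=2pt,topsep=2pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}_2^+(\R)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{T-embeddings of periodic dimer models\\ and maximal surfaces}
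\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A t-embedding of a dimer graph lifts to a discrete surface in $\R^{2,2}$. Chelkak, Laslier and Russkikh predicted that for large pieces of a periodic lattice these lifts converge to maximal surfaces. This was known for some exactly solvable domains. We prove the prediction in the liquid region of arbitrary Lipschitz domains of the square and hexagonal lattices, for arbitrary doubly periodic weights and with no regularity assumption on the embeddings. After a Lorentz similarity, the lifts converge along subsequences to spacelike maximal immersions, whose conformal structure is that of Kenyon and Okounkov. The proof rests on two further results. The angles of a t-embedding follow the dimer limit shape, including its frozen and gaseous parts. Moreover, wherever the slope is liquid, a t-embedding is locally close to a periodic one.
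\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper explains why maximal surfaces appear in the dimer model. The question has a geometric and a probabilistic background, and we describe them in this order.

A \emph{maximal surface} is a spacelike surface with vanishing mean curvature in a space of indefinite signature. Equivalently, it is the image of a conformal harmonic immersion. The discrete surfaces that concern us come from \emph{t-embeddings} \cite{KLRR,CLR1}. These are tilings of a planar domain by black and white convex polygons that can be folded flat along their edges. The tiling and its folding together form a discrete surface in $\R^{2,2}$, called the \emph{lift}. Affolter, Dellinger, M\"uller, Polly and Smeenk \cite{ADMPS1} identified the lift with a congruence of touching spheres in Lorentz space. In \cite{ADMPS2} they constructed special embeddings whose lifts are maximal in a discrete sense.

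The edge lengths of a t-embedding are the weights of a \emph{dimer model}. On a large piece of a periodic lattice, the height function of this model concentrates around a \emph{limit shape} \cite{CKP,KOS,Kuch}, which has frozen, gaseous and liquid parts. Kenyon and Okounkov \cite{KO} equipped the liquid part with a conformal structure, in which the fluctuations should be a Gaussian free field; see \cite{Huang} for recent progress on polygons. Chelkak, Laslier and Russkikh \cite{CLR2} proposed to read the conformal structure off the lift instead. Their convergence theorem \emph{assumes} that the lifts converge to a maximal surface, and that the embeddings satisfy two regularity conditions called \textsc{Lip} and \textsc{Exp-Fat}. They predicted that maximality is a general phenomenon.

The prediction has been confirmed for the uniform Aztec diamond \cite{CR,BNR1}, for tower graphs \cite{BNR1,KV}, for the uniform hexagon \cite{BNR2}, and for two families of doubly periodic Aztec diamonds \cite{BNR3}. These proofs start from exact formulas for the embedding. For general graphs there are existence theorems for t-embeddings \cite{KLRR,Gal,BLR}, but they do not address scaling limits.

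We prove the prediction in the liquid region of general domains, for all doubly periodic weights on the square and hexagonal lattices. We also show that the two conformal structures above agree, and that the regularity conditions hold there automatically. No formula for the embedding is used.

The proof has three steps. First, the angles of a t-embedding are the increments of a function, and we show that this function converges to the limit shape. Second, we show that near a liquid point the embedding is close to a periodic one, up to a Lorentz similarity. This is an analogue of the Rodin--Sullivan theorem for circle packings \cite{RS}. Third, the translation symmetry of the weights gives a conservation law on the lift, and this law forces the mean curvature to vanish.

Several tools are borrowed. Our maximum principle is an angular version of the martingale property of t-holomorphic functions \cite{CLR1}, which comes from the T-graphs of \cite{KS}. The second step follows the scheme of Savin \cite{Savin}, with a planar Harnack argument in the spirit of Serrin \cite{Serrin}. We also use the monotonicity trick of Minty \cite{Minty} and the rescaling of Zalcman \cite{Zalcman}. In the direction opposite to our first step, Kenyon \cite{Ken08} built T-graphs out of a given limit shape of the hexagonal lattice.

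Some questions remain open. We do not describe the lift on the frozen and gaseous regions, which are expected to collapse to points \cite{CLR2,BNR3}. Nor do we show that our normalization can be chosen to keep the boundary of a perfect t-embedding on its hyperboloid. Thus we verify the hypotheses of \cite{CLR2} in the liquid region but not up to the boundary, and we make no claim about fluctuations. We also leave out the slopes of real nodes of the spectral curve. Critical periodic Ising models sit at such a node, and their embeddings are studied in \cite{Chelkak}.

\subsection{Plan of the paper}

Section~\ref{sec:main} contains the definitions and the theorems. In Section~\ref{sec:periodic} we recall the periodic t-embeddings. In Section~\ref{sec:shape} we show that angle functions converge to the limit shape. Section~\ref{sec:max} establishes a maximum principle, from which we derive local rigidity in Section~\ref{sec:rigid}. Section~\ref{sec:surf} proves the convergence to maximal surfaces.

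\section{Main results}\label{sec:main}

Let $\Gamma$ be the square or the hexagonal lattice, drawn regularly in $\R^2$, and let $d$ be its degree. We fix positive edge weights that are invariant under a rank two group $\Lambda$ of colour-preserving translations, and a real $\Lambda$-periodic Kasteleyn matrix $K(b,w)$. The height function of a dimer cover increases by $\mathbf 1_{e\text{ is a dimer}}-1/d$ across an edge $e$ whose black end is on the left. We write $\N$ for the polygon of possible slopes and $\sigma:\N\to\R$ for the surface tension. A slope is \emph{liquid} if it lies in the interior of $\N$ and is not the slope of a $\Lambda$-periodic dimer cover. This excludes finitely many interior slopes.

\begin{definition}[\cite{KLRR,CLR2}]
Let $\G$ be a finite weighted plane bipartite graph. In its dual, replace the outer vertex by a cycle. A \emph{t-embedding} of $\G$ is an orientation preserving embedding $T$ of this dual such that the inner faces are convex polygons, the edge lengths are gauge equivalent to the weights, and the black angles at each inner vertex sum to $\pi$. It is \emph{perfect} if the outer polygon is tangential to a circle and its angles are bisected by the inner edges.
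\end{definition}

Suppose that $\G$ contains a simply connected piece of $\Gamma$. On this piece there are complex functions $F$ on white vertices and $G$ on black vertices, with $KF=0$ and $GK=0$, such that
\[
 dT=G(b)K(b,w)F(w),\qquad dO=G(b)K(b,w)\overline{F(w)}
\]
on the edge dual to $bw$, oriented with $b$ on the left \cite{KLRR,CLR1}. The second formula defines the \emph{origami map} $O$. The \emph{lift} is $X=(T,O)$, with values in $\C^2=\R^{2,2}$ equipped with the form $|T|^2-|O|^2$. We extend it to a piecewise affine map on the faces of the dual lattice.

We identify $\C^2$ with $\C\otimes_\R\C$ by $g\otimes f\mapsto(gf,g\bar f)$, so that $dX=K\,G\otimes F$. A \emph{Lorentz similarity} is a map $\Psi\otimes\Phi$ with $\Psi,\Phi\in\GL$, followed by a translation. It multiplies the quadratic form by $\det\Psi\det\Phi$.

\begin{definition}\label{def:disc}
Let $D$ be a Lipschitz Jordan domain. A \emph{discretization} of $D$ is a sequence of finite weighted plane bipartite graphs $\G_n$ such that:
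\begin{enumerate}
\item $\G_n$ contains a piece $\Gamma_n\subset nD$ of the weighted lattice, which is bounded by a simple cycle and contains all of $\Gamma\cap nD$ except a boundary layer of width $o(n)$;
\item every vertex of this cycle is joined to the outer face of $\G_n$ by a path of length $o(n)$ outside $\Gamma_n$;
\item $\G_n$ has a dimer cover whose height function, rescaled by $n$, converges locally uniformly in $D$.
\end{enumerate}
The \emph{limit shape} $h$ is the minimizer of $\int_D\sigma(\nabla h)$ with the boundary values of the limit in~(iii). The \emph{liquid region} is the set of points where $h$ is differentiable with liquid gradient.
\end{definition}

The minimizer is unique \cite{CKP,DSS}. The definition allows modifications of the lattice near the boundary, such as the contraction of the sides of an Aztec diamond.

Each liquid slope $s$ has a periodic t-embedding $T_s$, given by functions $F_s$ and $G_s$; see Section~\ref{sec:periodic}. Let $\zeta_s:\R^2\to\C$ be the linear part of $T_s$. The \emph{Kenyon--Okounkov structure} on the liquid region is the conformal structure for which $\zeta_{\nabla h(x)}$ is a $(1,0)$-form at each point $x$.

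\begin{theorem}\label{th:maximal}
Let $\G_n$ be a discretization of $D$. Let $T_n$ be t-embeddings of $\G_n$ that are perfect or have an outer face of degree $o(n)$, and let $X_n$ be their lifts. For every component $U$ of the liquid region there are Lorentz similarities $g_n$ with the following properties.
\begin{enumerate}
\item Every subsequence of $g_nX_n(n\,\cdot)$ has a further subsequence that converges locally uniformly on $U$.
\item Every limit is a spacelike immersion $U\to\R^{2,2}$ that is conformal and harmonic for the Kenyon--Okounkov structure. In particular, it is a maximal surface.
\item Write $g_nX_n=(T_n',O_n')$. Every point of $U$ has a neighbourhood, and constants $\kappa<1$ and $C$, such that for large $n$ the following holds there. All faces of $T_n'$ have inradius and diameter between $1/(Cn)$ and $C/n$, and $|O_n'(x)-O_n'(y)|\le\kappa|T_n'(x)-T_n'(y)|$ whenever $|T_n'(x)-T_n'(y)|\ge C/n$.
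\end{enumerate}
\end{theorem}

Statement (iii) implies \textsc{Lip} and \textsc{Exp-Fat} at the scale of the mesh. Some normalization is unavoidable, since a non-compact group of Lorentz isometries acts on the lifts. Without it we obtain the following alternative.

\begin{corollary}\label{cor:bounded}
If the maps $X_n(n\,\cdot)$ are bounded on $U$, then they are precompact for locally uniform convergence. Every limit is either a maximal immersion as in (ii), or has its image in a totally isotropic plane.
\end{corollary}

If the limit of the origami maps is locally a strict contraction, as in \cite{CLR2}, then the image in the second case is a point. In the language of \cite{ADMPS1}, Theorem~\ref{th:maximal} for the square lattice describes the scaling limits of embedded contact congruences with doubly periodic $X$-variables.

The other two theorems concern $F$ and $G$ separately. A \emph{corner} is a triple $c=(w,b,w')$, where $w'$ follows $w$ counterclockwise among the neighbours of $b$. It belongs to the black vertex $b$ and to one face of $\Gamma$.

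\begin{definition}
A solution of $KF=0$ is \emph{convex} if at every black vertex $b$ the vectors $K(b,w)F(w)$, in counterclockwise order of $w$, are the sides of a positively oriented strictly convex polygon. Let $\alpha_c$ be the interior angle of this polygon at the corner $c$, and let $\alpha^0_c=\pi-2\pi/d$. The \emph{angle function} of $F$ is defined on white vertices, up to a constant, by
\begin{equation}\label{eq:H}
 H(w')-H(w)=(\alpha^0_c-\alpha_c)/\pi .
\end{equation}
\end{definition}

By the Kasteleyn condition, the angles $\alpha_c$ around a face sum to an odd multiple of $\pi$. There are at most three of them, so the sum is $\pi$ and $H$ is well defined. For a t-embedding, $F$ and $G$ are both convex. We write $H^\circ$ for the angle function of $F$. We define $H^\bullet$ from $G$ by exchanging the colours and changing the sign.

\begin{theorem}\label{th:shape}
Let $T_n$ be t-embeddings of a discretization of $D$. Every subsequential limit of $H_n^\circ(n\,\cdot)/n$ or of $H_n^\bullet(n\,\cdot)/n$ minimizes $\int_D\sigma(\nabla\,\cdot)$ among the functions with the same boundary values. If the $T_n$ are perfect or have an outer face of degree $o(n)$, then both sequences converge to the limit shape, up to additive constants.
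\end{theorem}

We write $B_r(x)$ for the disk of radius $r$ around $x$, and $\osc$ for the oscillation of a function.

\begin{theorem}\label{th:rigid}
For every liquid slope $s_0$ there are $\eps_0,\gamma,C>0$ with the following property. Let $1/R\le\eps\le\eps_0$, and let $F$ be a convex solution on $B_R$ with $\osc_{B_R}(H-s_0\cdot x)\le\eps R$. Then for every $x\in B_{R/2}$ there are a slope $s(x)$ and a map $\Phi_x\in\GL$ such that
\[
 \left|\frac{\Phi_x^{-1}F(w)}{F_{s(x)}(w)}-1\right|\le CR^{-\gamma}\qquad\text{for }|w-x|\le R^\gamma .
\]
Moreover, $|s(x)-s_0|\le C\eps$ and $|s(x)-s(y)|\le C\big((1+|x-y|)/R\big)^\gamma$.
\end{theorem}

\begin{corollary}\label{cor:liouville}
Let $F$ be a convex solution on all of $\Gamma$, and let $s$ be liquid. If $\osc_{B_R}(H-s\cdot x)=o(R)$ along a sequence $R\to\infty$, then $F=\Phi F_s$ for some $\Phi\in\GL$.
\end{corollary}

\section{Periodic t-embeddings}\label{sec:periodic}

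\subsection{The spectral curve}

The spectral curve of $K$ is a Harnack curve \cite{KOS}. Each liquid slope corresponds to a pair of conjugate non-real smooth points of it. At such a point, $K$ has one-dimensional spaces of quasi-periodic left and right null vectors. By \cite[Section~4]{KLRR}, these null vectors define a periodic t-embedding. Of the two points, we choose the one for which this embedding preserves orientation. The liquid slopes then form a Riemann surface, and $t$ will denote a local coordinate on it. We write the null vectors as
\[
 F_s(w)=e^{k_s(w)}f_s(w),\qquad G_s(b)=e^{-k_s(b)}g_s(b).
\]
Here $k_s:\R^2\to\C$ is real-linear, $f_s$ and $g_s$ are periodic, and all three are locally holomorphic in $t$. We identify real linear forms on $\R^2$ with vectors.

\begin{proposition}\label{prop:periodic}
The function $\sigma$ is continuous and convex on $\N$, and it is analytic with positive Hessian at liquid slopes. For liquid $s$ the following holds.
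\begin{enumerate}
\item The solutions $F_s$ and $G_s$ are convex. Both angle functions equal $s\cdot x$ plus a periodic function, and $\Im k_s-\pi s$ is locally constant.
\item We have $T_s=\zeta_s+O(1)$ and $O_s=O(1)$. The map $\zeta_s$ is an orientation preserving isomorphism, and $\partial_tk_s$ is a nonzero complex multiple of it. The multiplier $e^{k_s(a)}$ is non-real for some $a\in\Lambda$.
\item There are $c>0$ and $e\in\R^2$ such that $\xi\wedge\Re k_s=-c\,\xi\cdot(\nabla\sigma(s)-e)$ for all $\xi\in\R^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
These facts are from \cite{KOS,KO,KLRR}, and we only match the conventions. The references give the dimer slope as $\pm\Im k_s/\pi$ plus a constant, while \eqref{eq:H} gives $\Im k_s/\pi$ plus a constant for the slope of $H$. The sign is locally constant in the weights. For uniform weights it is $+$, because by \cite{Ken02} the probabilities of the two edges of a corner sum to $1-\alpha_c/\pi$. The inequalities $0\le\alpha_c\le\pi$ for a linear function $H$ define exactly the polygon $\N$. So the slopes of angle functions lie in $\N$. Since liquid slopes are dense in $\N$, the two constants agree.

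The form $dO_s$ has unimodular multipliers, not all equal to $1$, so $O_s$ is bounded. Differentiate $\sum_wK(b,w)e^{k_s(w-b)}f_s(w)=0$ in $t$, multiply by $g_s(b)$, and sum over a fundamental domain. The terms with $\partial_tf_s$ cancel, which leaves $\sum_{bw}dT_s\;\partial_tk_s(w-b)=0$. By the bilinear relation on the torus, this says that $\zeta_s\wedge\partial_tk_s=0$.

Statement (iii) is the Legendre duality between $\sigma$ and the Ronkin function. The sign of $c$ follows from the convexity of $\sigma$, because $\partial_tk_s$ preserves orientation.
\end{proof}

We also need a piece of linear algebra. For all real $2\times2$ matrices $\Psi,\Phi$ with nonnegative determinants,
\begin{equation}\label{eq:norm}
 |\Psi\otimes\Phi|\le C\,\big|(\Psi\otimes\Phi)\circ(\zeta_s,0)\big|,
\end{equation}
locally uniformly in $s$. Indeed, the plane $(\C,0)$ is invariant under rotations of either factor. So we may take $\Psi$ and $\Phi$ diagonal, with their largest entries first, and evaluate on $1\otimes1-i\otimes i=(2,0)$.

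\subsection{Splitting the square lattice}\label{sec:split}

On the hexagonal lattice, every black vertex and every face has three corners. We reduce the square lattice to this situation by cutting each black quadrilateral along a diagonal. This replaces a black vertex by two trivalent ones, joined through a new white vertex. The value of $F$ at the new vertex is the diagonal, and the two new entries of $K$ are $1$ and $-1$. We let the two directions of the diagonal alternate on the lattice of black vertices. Then every face has exactly three corners.

Convex solutions stay convex. Their angle functions extend by \eqref{eq:H}, where $\alpha^0_c$ is now the angle in a bisected square. Sections~\ref{sec:ineq}, \ref{sec:max} and~\ref{sec:rigid} use this refined graph. In it, the three angles at each black vertex, and the three angles at each face, sum to $\pi$.

\section{Angle functions and limit shapes}\label{sec:shape}

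By the bounds $0<\alpha_c<\pi$, rescaled angle functions are precompact up to constants, and their limits have gradients in $\N$. In this section, $h$ denotes such a limit of $H^\circ$. The case of $H^\bullet$ is symmetric.

\subsection{A variational inequality}\label{sec:ineq}

For $\eps>0$ let $\chi_\eps(x)=\operatorname{sign}(x)\max(|x|-\eps,0)$.

\begin{lemma}\label{lem:ineq}
Let $D'\Subset D$ be a polygon. Let $h'$ be a continuous function on $D'$ with finitely many affine pieces, all of liquid slope, and with $|h'-h|<\eps$ on $\partial D'$. Then
\begin{equation}\label{eq:minty}
 \int_{D'}\nabla\sigma(\nabla h')\cdot\nabla\chi_\eps(h'-h)\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
We compare $F=F_n$ with a family of triangles modelled on $h'$.

\emph{The triangles.} Let $s_i$ be the slope of $h'$ on its $i$-th piece, and let $P_i$ be the periodic part of the angle function of $F_{s_i}$. Fix a symmetric mollifier $m$ of large radius $L$, independent of $n$. Let $\eta_i$ be the convolution of $m$ with the indicator of the $i$-th piece, dilated by $n$. Put
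\[
 H'=\big(nh'(\cdot/n)\big)*m+\sum_i\eta_iP_i ,
\]
and define angles $\alpha_c'$ from $H'$ by \eqref{eq:H}. Up to $O(1/L)$, they are convex combinations of the angles of the $F_{s_i}$. Hence they are bounded away from $0$ and $\pi$.

For each black vertex $b$, choose numbers $F_b'(w)$ at its neighbours such that
\[
 \sum_wK(b,w)F_b'(w)=0,\qquad \arg F_b'(w)=\arg F(w)+\pi(H'-H)(w).
\]
This amounts to choosing a triangle with angles $\alpha'$. For a corner $c=(w,b,w')$ let $\delta_c=\log|F_b'(w')/F_b'(w)|$. These numbers are bounded, and they sum to zero around each black vertex. Inside the $i$-th piece, away from its edges, they are the increments of $\log|F_{s_i}|$. Let $\mu_p$ be the sum of $\delta_c$ around a face $p$; the corners run clockwise around $p$. Then $\sum_p|\mu_p|=O(n)$. By Stokes' formula, the measures with mass $\mu_p/n$ at $p/n$ converge weakly to $-d(\Re k_{\nabla h'})$.

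\emph{A function of three lines.} Rotate $F$ so that $\psi=\Re F$ has no zeros. Set
\[
 \theta_w=\pi(H'-H)(w)+\arg^*F(w),
\]
where $\arg^*\in(-\pi/2,\pi/2)$ is the argument modulo $\pi$. Across a corner, $\theta_{w'}-\theta_w$ equals $-\alpha_c'$ or $\pi-\alpha_c'$.

Given a corner $c$ and $\rho\in\R$, consider the two lines in $\C$ with unit normals $e^{i\theta_w}$ and $e^{i\theta_{w'}}$, at distances $1$ and $e^\rho$ from the origin. Follow the first line from its point closest to the origin to the intersection, and then follow the second line to its closest point. Along this path, $\arg f$ has a continuous branch running from $\theta_w$ to $\theta_{w'}$. Let $\vartheta$ be its value at the intersection, so that $|\vartheta-\theta_w|<\pi/2$. With $\chi=\chi_{\pi\eps n}$, define
\[
 E_c(\rho)=\int\chi(\arg f)\,d\log|f|
 =\int_{\theta_w}^{\vartheta}\chi(\theta)\tan(\theta-\theta_w)\,d\theta
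 +\int_{\vartheta}^{\theta_{w'}}\chi(\theta)\tan(\theta-\theta_{w'})\,d\theta .
\]
Since $\rho=\log\cos(\vartheta-\theta_{w'})-\log\cos(\vartheta-\theta_w)$, differentiation gives
\begin{equation}\label{eq:dE}
 E_c'(\rho)=\chi(\vartheta)=\chi(\theta_w)+O(1).
\end{equation}
Near $n\,\partial D'$ all $E_c$ vanish.

Take the three corners of a black vertex or of a face, with parameters $\rho$ that sum to zero. After scaling, the three paths join to form the boundary of a triangle, plus segments traversed twice. The triangle does not surround the origin, because the branch of $\arg f$ closes up. Its consecutive sides turn by $-\alpha_c'$ modulo $\pi$, and these three angles $\alpha'_c$ sum to $\pi$. So it is positively oriented or degenerate. Therefore
\begin{equation}\label{eq:area}
 \sum_cE_c=-\iint\chi'(\arg f)\,d\log|f|\wedge d\arg f\le0 .
\end{equation}

\emph{Summation.} Let $\rho_c=\log|\psi(w')/\psi(w)|$. At a black vertex $b$, use the parameters $\rho_c-\delta_c$. The three lines are then $\{f:\Re(\bar fF_b'(w))=\psi(w)\}$. They are concurrent, because $\psi$ and $F_b'$ satisfy the same linear relation. So the sum in \eqref{eq:area} vanishes.

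At a face $p$, use the same parameters, but add $\mu_p$ to one of them so that they sum to zero. Each corner belongs to one black vertex and one face. We sum \eqref{eq:area} over all faces, subtract the sum over all black vertices, and use \eqref{eq:dE}. This gives
\[
 \sum_p\mu_p\,\chi(\theta_{w(p)})\le C\sum_p|\mu_p|=O(n),
\]
where $w(p)$ is a white vertex of $p$. Now $\theta/(\pi n)$ converges uniformly to $h'-h$. Dividing by $n^2$, we obtain $\int d\chi_\eps(h'-h)\wedge\Re k_{\nabla h'}\le0$. By Proposition~\ref{prop:periodic}(iii), this is \eqref{eq:minty}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:shape}, first part]
Inequality \eqref{eq:minty} extends to Lipschitz functions $h'$ on $D$ whose gradient is liquid almost everywhere and stays in a compact subset of the interior of $\N$. To see this, mollify $h'$, interpolate it on a fine triangulation, and tilt it slightly to avoid the excluded slopes. The gradients converge almost everywhere, and $\nabla\sigma$ is bounded on such a compact set. So the first factor in \eqref{eq:minty} converges boundedly, while the second converges weakly.

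Let $h^*$ be the minimizer with the boundary values of $h$, and fix $\eps>0$. Let $g$ be $(1-\delta)h^*$ plus a much smaller generic linear function. For small $\delta$ we have $|g-h|<\eps$ near $\partial D$. The extended inequality applies to $h_\tau=h+\tau(g-h)$, with threshold $\tau\eps$, for almost every $\tau\in(0,1)$. It gives
\[
 \int_{\{|g-h|>\eps\}}\frac{d}{d\tau}\sigma(\nabla h_\tau)\ge0,
 \qquad\text{hence}\qquad
 \int_{\{|g-h|>\eps\}}\big(\sigma(\nabla g)-\sigma(\nabla h)\big)\ge0 .
\]
Let $\delta\to0$, and then let $\eps\to0$ through generic values. Since $\nabla h=\nabla h^*$ almost everywhere on $\{h=h^*\}$, we get $\int\sigma(\nabla h)\le\int\sigma(\nabla h^*)$.
\end{proof}

\subsection{Boundary values}

\begin{proof}[Proof of Theorem~\ref{th:shape}, second part]
Join two points of $\partial D$ by a simple polygonal line in $D$. Follow it across $\Gamma_n$ by a simple lattice path $P$ of bounded total turning. Prolong both ends of $P$ to the outer face by $o(n)$ steps, and close it up along the outer boundary. If the two prolongations meet, close it up there instead. We obtain a simple cycle, and we orient it so that the enclosed subgraph $\mathcal R$ lies on its left. Let $N_\bullet$ and $N_\circ$ be the numbers of black and white vertices of $\mathcal R$, including those on the cycle.

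For a black vertex $b$ of the cycle, let $\Theta_b$ be the sum of the exterior angles $\pi-\alpha_c$ over its corners in $\mathcal R$. The exterior angles at each black vertex inside the cycle sum to $2\pi$, and the interior black angles at each face sum to $\pi$. With Euler's formula, this gives
\begin{equation}\label{eq:GB}
 \sum_{b\in\text{cycle}}(1-\Theta_b/\pi)=N_\bullet-N_\circ+1 .
\end{equation}
Every term has modulus at most $1$, so the prolongations contribute $o(n)$. So does the outer arc, if the outer face has degree $o(n)$. If the embedding is perfect, the two sides of a boundary polygon that adjoin its outer side lie on lines through the center of the circle. Then $\pi-\Theta_b$ is the angle under which the outer side is seen from the center, and the arc contributes $O(1)$.

Let $l_v$ be the number of faces of $\Gamma$ at a vertex $v\in P$ that lie on the left of $P$. By \eqref{eq:H} and \eqref{eq:GB}, the increment of $H^\circ$ along $P$ is
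\[
 N_\bullet-N_\circ+\sum_{b\in P}(2l_b/d-1)+o(n).
\]
The net number of dimers that leave $\mathcal R$ from black vertices is $N_\bullet-N_\circ$. Hence the increment of the dimer height along the right side of $P$ is
\[
 N_\bullet-N_\circ+\sum_{b\in P}l_b/d-\sum_{w\in P}l_w/d+o(n).
\]
The difference is $\sum_{v\in P}(l_v/d-1/2)+o(n)$. Up to sign, the last sum is the total turning of $P$ divided by $2\pi$, so it is bounded. Thus $h$ has the boundary values of the limit shape, up to a constant. The first part and the uniqueness of the minimizer complete the proof.
\end{proof}

\section{A maximum principle}\label{sec:max}

Let $F$ and $F'$ be convex solutions on the same piece of the lattice. Normalize their angle functions so that $\pi(H'-H)$ is a branch of $\arg(F'/F)$. For each black vertex $b$ there is a unique $M_b\in\GL$ with $M_bF(w)=F'(w)$ at the three neighbours $w$. The function $v\mapsto\arg(M_bv/v)$ has a continuous branch that equals $\pi(H'-H)(w)$ at $v=F(w)$ for each of them. Fix a vector $v$ that is parallel to no $F(w)$, and set
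\[
 u(b)=-\tfrac1\pi\arg(M_bv/v).
\]
Then $|u(b)-(H-H')(w)|<1$ for every neighbour $w$ of $b$. So $u$ is a refinement of $H-H'$.

Each corner $(w,b,w')$ determines a sector of lines through the origin. It has angle $\alpha_c$ and runs counterclockwise from $\R F(w')$ to $\R F(w)$. The three sectors at a black vertex tile the projective line, and so do the three sectors at a face. Let $p(b)$ be the face of the corner at $b$ whose sector contains $v$. The map $p$ is injective.

We call the other two black vertices of $p(b)$ the \emph{successors} of $b$. A \emph{directed path} passes from each black vertex $b$ through $p(b)$ to a successor. These paths depend on $F$ and $v$, but not on $F'$. Since $p$ is injective, two directed paths that meet in the plane have a black vertex in common.

\begin{lemma}\label{lem:max}
From every black vertex of a finite piece there is a directed path to the boundary along which $u$ does not decrease. There is also one along which $u$ does not increase.
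\end{lemma}

\begin{proof}
Let $b_1=b$, $b_2$, $b_3$ be the black vertices of $p(b)$, and let $M_1,M_2,M_3$ be their maps. Number them so that the sector of $b_j$ is $(\varphi_{j-1},\varphi_j)$, where $\varphi_3=\varphi_0+\pi$. The maps $M_j$ and $M_{j+1}$ agree on the line of direction $\varphi_j$, with indices modulo $3$. We may assume that $v=1$. This line is then spanned by $c_j+i$, where $c_j=\cot\varphi_j$ and $c_1>c_2>c_3$. Summing the three identities $(M_j-M_{j+1})(c_j+i)=0$ gives
\[
 (c_1-c_3)M_1v=(c_1-c_2)M_2v+(c_2-c_3)M_3v .
\]
Let $\varphi_j'$ be the corresponding directions for $F'$. The lifted arguments of $M_1v$ and $M_2v$ both lie in $(\varphi_2'-\pi,\varphi_1')$. Those of $M_1v$ and $M_3v$ both lie in $(\varphi_0',\varphi_2')$. Both intervals are shorter than $\pi$. Hence $u(b_1)$ lies strictly between $u(b_2)$ and $u(b_3)$, unless all three values are equal.

Suppose that no nondecreasing path from $b$ reaches the boundary. Among the vertices reached by such paths, let $S$ be the set where $u$ is largest. By the above, $S$ contains the successors of its elements. So the $3|S|$ corners at the faces of $p(S)$ all belong to vertices of $S$, and they are therefore all the corners of $S$. Then $S$ contains every black vertex that shares a face with $S$. This is impossible for a set that avoids the boundary. The second statement is proved in the same way.
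\end{proof}

We write $u^s$ for the function $u$ obtained with $F'=F_s$. From now on, $\K$ is a small closed disk of liquid slopes. The constants below depend on $\K$, but not on $F$ or $v$.

\begin{lemma}\label{lem:barrier}
Let $s,s'\in\K$.
\begin{enumerate}
\item We have $u^{s'}=u^s-(s'-s)\cdot x+\mathrm{const}+O(|s'-s|)$.
\item Let $r\ge1$ and $q(x)=\beta\,\zeta_s(x-x_0)^2$, where $\beta\in\C$ and $\eta=|\beta|r^2$ is small. There is a convex solution $F'$ on $B_r(x_0)$ for which $u=u^s-\Im q+O(\eta^2+\eta/r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a solution equals $\lambda F_s(1+O(\delta))$ at the neighbours of $b$, with $\lambda\in\C\setminus\{0\}$ and $\delta$ small. The triangles of $F_s$ are uniformly nondegenerate. So this solution is convex at $b$, and passing to it from $F_s$ multiplies $M_b$ on the left by $\lambda(I+O(\delta))$. This turns the vector $M_bv$ by $\arg\lambda+O(\delta)$, whatever $M_b$ is.

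For (i), take $\lambda=e^{(k_{s'}-k_s)(b)}$ and $\delta=|s'-s|$. For (ii), note that the second $t$-derivative of $e^{-k_s(x_0)}F_s$ is again a solution. It equals
\[
 e^{-k_s(x_0)}F_s(w)\big(\partial_tk_s(w-x_0)^2+O(1+|w-x_0|)\big).
\]
Adding a suitable multiple of it to $F_s$ gives a solution $F'=F_s(1+\pi q+O(\eta/r))$. Now take $\lambda=1+\pi q(b)$ and $\delta=\eta/r$.
\end{proof}

\section{Rigidity}\label{sec:rigid}

The next two lemmas concern the following situation. We have radii $R_n\to\infty$, amplitudes $A_n>0$ with $A_n/R_n\to0$, and slopes $s_n$ converging to an interior point $s$ of $\K$. We also have convex solutions $F_n$ on $R_n\Omega$, for a fixed domain $\Omega$, and directions $v_n$. On the rescaled black vertices we define
\[
 U_n(x)=\big(u^{s_n}(R_nx)-\mathrm{const}_n\big)/A_n .
\]
Disks, rectangles and harmonic functions in these two lemmas refer to the coordinate $\zeta=\zeta_s$.

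\begin{lemma}\label{lem:compare}
Let $Q\Subset\Omega$ be a disk or a rectangle, and let $\phi$ be harmonic near $\overline Q$. From every black vertex in $Q$ there is a directed path, ending within $o(1)$ of $\partial Q$, along which $U_n-\phi$ never falls more than $o(1)$ below its initial value. The same holds for $\phi-U_n$.
\end{lemma}

\begin{proof}
We drop the index $n$. It suffices to prove the first claim for $\phi_\eps=\phi-\eps|\zeta|^2$, for each fixed $\eps>0$. Since $A=o(R)$, we can choose $r$ with
\[
 \sqrt R\ll r\ll R/\sqrt{1+A}.
\]
Then $\eta=Ar^2/R^2$ satisfies $\eta=o(1)$, $\eta=o(A)$ and $A/R=o(\eta)$.

Let $x_0$ be a black vertex in $RQ$. On $B_r(x_0)$, Taylor's formula gives
\[
 A\phi_\eps(x/R)=\mathrm{const}+\ell\cdot x+\Im q(x)-\eps\frac{A}{R^2}|\zeta(x-x_0)|^2+o(\eta).
\]
Here $|\ell|=O(A/R)$, and $q$ is a multiple of $\zeta(x-x_0)^2$ of size $O(\eta)$. The slope $s'=s_n+\ell$ tends to $s$, so we may replace $\zeta$ by $\zeta_{s'}$ in $q$. Both parts of Lemma~\ref{lem:barrier} now give a convex solution $F'$ whose function $u$ satisfies
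\[
 u^{s_n}-A\phi_\eps(\cdot/R)=u+\eps\frac{A}{R^2}|\zeta(x-x_0)|^2+\mathrm{const}+o(\eta)\qquad\text{on }B_r(x_0).
\]
By Lemma~\ref{lem:max}, there is a directed path from $x_0$ to the boundary of this ball along which $u$ does not decrease. Along it, the left side drops by at most $o(\eta)=o(A)$. At its end, the left side is strictly larger than at $x_0$. We repeat the construction from the endpoint. The values at the successive endpoints increase strictly, so after finitely many steps we come within $O(r)$ of $R\,\partial Q$. The second claim is symmetric.
\end{proof}

\begin{lemma}\label{lem:harnack}
If the $U_n$ are uniformly bounded, then a subsequence converges locally uniformly to a harmonic function.
\end{lemma}

\begin{proof}
We first prove a Harnack inequality. Suppose that $U_n\ge0$ on a disk, which we scale to be $B_1$. Suppose also that $U_n\le a$ at some vertex of $B_{1/4}$, where $a>0$ is fixed. We claim that $U_n\le Ca$ on $B_{1/4}$ for large $n$, with an absolute constant $C$.

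Take a segment of length $l\le2$ in $B_{0.9}$ that starts at a vertex with $U_n\le a$. In Cartesian coordinates with this vertex as origin and the segment as first axis, let
\[
 \phi=2a\,e^{kx_1}\cos kx_2,\qquad Q=(-1/k,l)\times(-\pi/2k,\pi/2k),\qquad k=1000 .
\]
Lemma~\ref{lem:compare} gives a path along which $U_n-\phi\le-a+o(1)$. Since $U_n\ge0$, we have $\phi\ge a-o(1)$ on this path. On three sides of $Q$ we have $\phi\le2a/e$, so the path ends at the side $x_1=l$. Along it, $U_n\le\phi\le2e^{2k}a$.

Using this five times, we can follow a polygonal line that leaves $B_{1/4}$, runs around it and crosses itself. We obtain a directed path that surrounds $B_{1/4}$, on which $U_n\le Ca$. From any vertex of $B_{1/4}$, a nondecreasing path of Lemma~\ref{lem:max} meets it in a black vertex. This proves the claim.

Apply the claim to $U_n$ minus its minimum on a disk. Along any subsequence on which the extrema converge, the limiting oscillation decreases by the factor $1-1/C$ when the radius is divided by $4$. So the $U_n$ are asymptotically equicontinuous, and a subsequence converges to a continuous function $U$. By Lemma~\ref{lem:compare}, the difference of $U$ and any harmonic polynomial attains its extrema over each disk on the boundary. Hence $U$ is harmonic.
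\end{proof}

\begin{lemma}\label{lem:flat}
Let $\K'$ be a compact subset of the interior of $\K$. There are $\eps_1,R_1,C>0$ and $\nu\in(0,1)$ with the following property. If $s\in\K'$, $\eps\le\eps_1$ and $\osc_{B_R}u^s\le\eps R$, then there is a slope $s'$ with $|s'-s|\le C\eps$ and
\[
 \osc_{B_r}u^{s'}\le C\eps\,r\,(r/R)^\nu\qquad\text{for }R_1\le r\le R .
\]
\end{lemma}

\begin{proof}
We first show that for some $\tau<1/2$, and all large $R$ and small $\eps$, there is a slope $s'=s+O(\eps)$ with $\osc_{B_{\tau R}}u^{s'}\le\frac12\eps\tau R$. Choose $\tau$ so that every function of oscillation at most $1$ on $B_1$, harmonic for some slope in $\K$, is within $\tau/8$ of its linearization on $B_\tau$. Suppose that the statement fails along a sequence with $R_n\to\infty$ and $\eps_n\to0$. Lemma~\ref{lem:harnack}, with $A_n=\eps_nR_n$, gives a harmonic limit $U$. By Lemma~\ref{lem:barrier}(i), the slope $s_n+\eps_n\nabla U(0)$ has the required property for large $n$, since the error $O(\eps_n)$ is $o(A_n)$. This is a contradiction.

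Now iterate, with a slightly larger set in place of $\K'$, as long as the radius stays large. At step $j$ the slope changes by $O(2^{-j}\eps)$. By Lemma~\ref{lem:barrier}(i), the last slope satisfies the claim with $\tau^\nu=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rigid}]
We have $u^s=H-s\cdot x+\mathrm{const}+O(1)$ for every $s\in\K$ and every $v$. So Lemma~\ref{lem:flat}, applied on $B_{R/4}(x)$, gives a slope $s=s(x)$ with $|s-s_0|\le C\eps$ and
\begin{equation}\label{eq:flatH}
 \osc_{y\in B_r(x)}(H(y)-s\cdot y)\le C\big(r(r/R)^\nu+1\big)\qquad\text{for }r\le R/4 .
\end{equation}
Let $r_1=R^{\nu/(1+\nu)}$, which is large if $\eps_0$ is small. Comparing \eqref{eq:flatH} at $x$ and at $y$, on the scale $\max(|x-y|,r_1)$, gives the H\"older estimate for $s(\cdot)$.

Choose $\Phi_x$ so that $\Phi_x^{-1}F=F_s$ at the neighbours of a black vertex $b_0$ next to $x$, and replace $F$ by $\Phi_x^{-1}F$. This changes $H$ by a constant plus $O(1)$. So by \eqref{eq:flatH}, the function $u^s$ has bounded oscillation on $B_{r_1}(x)$, uniformly in $v$. Apply Lemma~\ref{lem:flat} again, with radius $r_1$ and $\eps=C/r_1$, and return to the slope $s$ by Lemma~\ref{lem:barrier}(i). We obtain
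\[
 \osc_{B_r(x)}u^s\le Cr/r_1\qquad\text{for }R_1\le r\le r_1 .
\]
This holds for a dense set of directions $v$, hence for all of them.

Since $M_{b_0}=I$, each map $M_b$ with $b\in B_r(x)$ turns every direction by $O(r/r_1)$. For $r\ll r_1$ this means that $M_b=m_b(I+O(r/r_1))$ with $m_b>0$. Two black vertices with a common neighbour $w$ have maps that agree on $F(w)$. So their factors $m_b$ have ratio $1+O(r/r_1)$. It follows that $M_b=I+O(r^2/r_1)$ on $B_r(x)$ for $r\le\sqrt{r_1}$. Take $r=2r_1^{1/3}$ and $\gamma=\nu/(3+3\nu)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
Apply Theorem~\ref{th:rigid} at the origin, with $R\to\infty$ and $\eps\to0$. Then $s(0)\to s$. After a normalization of $f_s$ that is continuous in $s$, the maps $\Phi_0$ converge, as one sees on a single black triangle. The limit $\Phi$ satisfies $F=\Phi F_s$.
\end{proof}

\section{Maximal surfaces}\label{sec:surf}

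We now assume the hypotheses of Theorem~\ref{th:maximal}, and we drop the index $n$ from $F$, $G$ and $X$. By Theorem~\ref{th:shape}, both angle functions converge to the limit shape $h$. At a point of the liquid region, $h$ is differentiable with liquid gradient. So Theorem~\ref{th:rigid} applies to $F$ and to $G$ on a disk $\mathcal B$ around the corresponding lattice point, with radius proportional to $n$. It gives slopes $s(x)$ and $\tilde s(x)$, and maps $\Phi_x$ and $\Psi_x$. We recenter the periodic solutions at $x$, writing $e^{k_s(w-x)}f_s(w)$ and $e^{-k_{\tilde s}(b-x)}g_{\tilde s}(b)$, and we put $\Xi_x=\Psi_x\otimes\Phi_x$.

By the H\"older estimate and \eqref{eq:flatH}, both slope fields converge uniformly to $\nabla h$ after rescaling. In particular, the liquid region is open and $h$ is $C^{1,\gamma}$ there. Being a minimizer, $h$ solves $\operatorname{div}\nabla\sigma(\nabla h)=0$ there, and so it is smooth. By Proposition~\ref{prop:periodic}, the real and imaginary parts of the $1$-form $k_{\nabla h}$ are closed. Therefore
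\begin{equation}\label{eq:burgers}
 0=d(k_{\nabla h})=dt\wedge\partial_tk .
\end{equation}
This is the complex Burgers equation of \cite{KO}. It says that $t(\nabla h)$ is holomorphic for the Kenyon--Okounkov structure.

We use the injectivity of $T$ through the following remark.

\begin{remark}\label{rem:inj}
Suppose that Lorentz similar images $(\hat T_n,\hat O_n)$ of rescaled lifts converge locally uniformly on $\C$ to $(f,0)$, where $f$ is entire and nonconstant. Then $f$ is affine. Indeed, the original embedding is the projection of the lift along a negative definite plane. In the new coordinates this plane is $\{(A_nO,O)\}$ for a real-linear map $A_n$ of norm less than $1$. So the maps $\hat T_n-A_n\hat O_n$ are injective, and they converge to $f$. By invariance of the degree, $f$ is injective.
\end{remark}

\begin{lemma}\label{lem:slopes}
On $\mathcal B$ we have $|s(x)-\tilde s(x)|\le Cn^{-\gamma}$.
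\end{lemma}

\begin{proof}
Otherwise there are points $x=x_n$ at which $r=1/|s-\tilde s|$ is $o(n^\gamma)$. We know that $r\to\infty$. At distance $O(r)$ from $x$,
\[
 \Xi_x^{-1}dX=e^{(k_s-k_{\tilde s})(y-x)}\,(dT_s,dO_s)+o(1).
\]
Rescale the source and the target by $r$. Proposition~\ref{prop:periodic}(ii) gives a subsequential limit $(f,0)$ with $df=e^{\omega\zeta}d\zeta$ and $\omega\ne0$. This contradicts Remark~\ref{rem:inj}.
\end{proof}

\subsection{A conservation law}

After shrinking $\mathcal B$, we can choose $a\in\Lambda$ such that $z_s=e^{k_s(a)}$ stays away from the real axis for all slopes that occur. Since $K$ is periodic, $F(\cdot+a)$ is again a solution. So the form
\[
 dY=K(b,w)\,G(b)\otimes F(w+a)
\]
is closed. For the periodic embedding, its primitive is $(z_sT_s,\bar z_sO_s)$.

Let $L=n^{\gamma/2}$. By Theorem~\ref{th:rigid} and Lemma~\ref{lem:slopes}, on $B_{3L}(x)$ the forms $\Xi_x^{-1}dX$ and $\Xi_x^{-1}dY$ differ from the periodic ones by $O(1/L)$. Hence, with $s=s(x)$,
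\[
 \Xi_x^{-1}X=\mathrm{const}+(\zeta_s,0)+O(1),\qquad
 \Xi_x^{-1}Y=\mathrm{const}+(z_s\zeta_s,0)+O(1)\qquad\text{on }B_{3L}(x).
\]
Let $\bar X$ and $\bar Y$ be the convolutions of $X$ and $Y$ with a smooth symmetric mollifier of radius $L$, and let $P=\nabla\bar X$. Then
\begin{equation}\label{eq:P}
 \Xi_x^{-1}(X-\bar X)(x)=O(1),\qquad \Xi_x^{-1}P=(\zeta_{s(x)},0)+O(1/L)\quad\text{on }B_L(x).
\end{equation}
Let $Z(x)=\zeta_s^{-1}z_s\zeta_s$, a linear map of $\R^2$. Using \eqref{eq:norm}, we obtain
\begin{equation}\label{eq:CR}
 \nabla\bar Y=PZ+E,\qquad |E|\le C|P|/L .
\end{equation}
This remains true, with the same constant, after any Lorentz similarity.

Since $z_s$ is not real, the equation $\operatorname{curl}(PZ+E)=0$ is a uniformly elliptic equation in divergence form for each coordinate of $\bar X$. Its coefficients satisfy the H\"older estimate of Theorem~\ref{th:rigid}. This gives a Schauder estimate, again valid after any Lorentz similarity: if $|P|\le M$ on a disk $B_{2r}\subset\mathcal B$ with $r\ge L$, then
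\begin{equation}\label{eq:schauder}
 |P(y)-P(y')|\le CM\big((|y-y'|/r)^\gamma+L^{-1}\log n\big)\qquad\text{for }y,y'\in B_r .
\end{equation}
Indeed, let $\omega(\rho)$ be the $L^2$ mean oscillation of $P$ on a disk of radius $\rho\ge1$. Comparison with the solution of the constant coefficient equation with the same boundary values gives
\[
 \omega(\tau\rho)\le C\tau\,\omega(\rho)+C_\tau M\big(L^{-1}+(\rho/n)^\gamma\big).
\]
For small $\tau$, iteration yields $\omega(\rho)\le CM((\rho/r)^\gamma+L^{-1})$. We sum this over the dyadic scales between $L$ and $|y-y'|$. Below the scale $L$ we use \eqref{eq:P} and \eqref{eq:norm}.

\subsection{Compactness}

Fix a small $\eta>0$. Let $r(x)\le\dist(x,\partial\mathcal B)$ be the largest radius such that
\[
 |\Xi_x^{-1}(P(y)-P(x))|\le\eta\qquad\text{for all }y\in B_{r(x)}(x).
\]
For such $y$, the similarity $\Xi_x^{-1}\Xi_y$ maps $(\zeta_{s(y)},0)+O(1/L)$ to $(\zeta_{s(x)},0)+O(\eta)$. By \eqref{eq:norm} it is bounded. Its conformal factor is bounded below, since the image is uniformly spacelike. So its inverse is bounded as well.

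\begin{lemma}\label{lem:zalcman}
There is $c>0$ such that $r(x)\ge c\,\dist(x,\partial\mathcal B)$ for all $x\in\mathcal B$ and all large $n$.
\end{lemma}

\begin{proof}
By \eqref{eq:P}, we have $r(x)\ge\min(L,\dist(x,\partial\mathcal B))$. Suppose that the supremum of $\dist(x,\partial\mathcal B)/r(x)$ tends to infinity along a subsequence. Choose $x_n$ that attains at least half of it, and put $r_n=r(x_n)$. Then $L\le r_n=o(n)$. Moreover, $r(y)\ge r_n/4$ whenever $|y-x_n|\le\frac12\dist(x_n,\partial\mathcal B)$. Consider
\[
 \hat X_n(y)=r_n^{-1}\,\Xi_{x_n}^{-1}\big(\bar X(x_n+r_ny)-\bar X(x_n)\big).
\]
By chaining disks, the similarities $\Xi_{x_n}^{-1}\Xi_{x_n+r_ny}$ and their inverses are bounded for $y$ in compact sets. By \eqref{eq:schauder}, a subsequence of $\hat X_n$ converges locally in $C^1$ to a map $\hat X=(\hat T,\hat O)$ on the whole plane. The slopes converge to a constant, with coordinate $\zeta$. By \eqref{eq:P}, $\hat X$ is a conformal spacelike immersion with $\nabla\hat X(0)=(\zeta,0)$. By \eqref{eq:CR}, it is harmonic. By the definition of $r_n$, it is not affine.

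We now argue as in Calabi's Bernstein theorem. The $\zeta$-derivatives $a_1,a_2,a_3,a_4$ of $\hat T$, $\overline{\hat T}$, $\hat O$, $\overline{\hat O}$ are entire. They satisfy
\[
 a_1a_2=a_3a_4,\qquad |a_1|^2+|a_2|^2>|a_3|^2+|a_4|^2 .
\]
Therefore $(|a_1|-|a_2|)^2>0$. Since $|a_1|>|a_2|$ at the origin, this holds everywhere. Next,
\[
 (|a_1|^2-|a_3|^2)(|a_1|^2-|a_4|^2)=|a_1|^2\big(|a_1|^2+|a_2|^2-|a_3|^2-|a_4|^2\big)>0 .
\]
So $a_3/a_1$ and $a_4/a_1$ are bounded entire functions, and they vanish at the origin. Hence $a_2=a_3=a_4=0$, and $\hat X=(f,0)$ with $f$ entire. By \eqref{eq:P}, the unmollified lifts have the same limit. Remark~\ref{rem:inj} shows that $f$ is affine, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:maximal}]
Fix $x_0\in U$, and let $g_n(p)=n^{-1}\Xi_{nx_0}^{-1}(p-X(nx_0))$. Every compact subset of $U$ is reached from $x_0$ by a chain of boundedly many disks of Lemma~\ref{lem:zalcman}. Where two disks $\mathcal B$ overlap, their similarities $\Xi_x$ differ by a bounded similarity with bounded inverse, by \eqref{eq:P} and \eqref{eq:norm}. So the maps $\Xi_{nx_0}^{-1}\Xi_{nx}$ and their inverses are bounded for $x$ in compact subsets of $U$. By \eqref{eq:schauder}, the maps $g_n\bar X(n\,\cdot)$ are locally precompact in $C^1$. By \eqref{eq:P}, they differ from $g_nX(n\,\cdot)$ by $O(1/n)$. This proves (i).

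Let $X_\infty$ be a limit. By \eqref{eq:P}, its differential at $x$ is the image of $(\zeta_{\nabla h(x)},0)$ under a linear Lorentz similarity. So $X_\infty$ is a spacelike immersion, and it is conformal for the Kenyon--Okounkov structure. In the limit, \eqref{eq:CR} becomes
\[
 d\big(z\,\partial X_\infty+\bar z\,\bar\partial X_\infty\big)=0,\qquad z=e^{k_{\nabla h}(a)},
\]
for each real coordinate of $X_\infty$. By \eqref{eq:burgers}, the function $z$ is holomorphic. The equation therefore reduces to $(z-\bar z)\,\partial\bar\partial X_\infty=0$. Since $z$ is not real, $X_\infty$ is harmonic. This proves (ii).

By Theorem~\ref{th:rigid}, each face of $n\,g_nX$ is close to the image of a periodic face under a bounded similarity with bounded inverse. It lies in a totally isotropic plane, on which $|T|=|O|$. So its projection to the first factor has bounded diameter, and its inradius is bounded below. By \eqref{eq:P} and \eqref{eq:schauder}, on a small macroscopic disk the increment of $n\,g_nX$ from $y$ to $y'$ is the image of $y'-y$ under a uniformly spacelike linear map, up to $O(1)$ and a small multiple of $|y'-y|$. This proves (iii).
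\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
Let $\Psi_n\otimes\Phi_n$ be the linear part of $g_n^{-1}$, and pass to a subsequence along which $g_nX_n(n\,\cdot)\to X_\infty$. Suppose that the norms $|\Psi_n\otimes\Phi_n|$ are unbounded. Dividing by them gives a nonzero limit $\Psi\otimes\Phi$. It annihilates $dX_\infty$, because the $X_n$ are bounded. This contradicts \eqref{eq:norm} at $x_0$.

So along a further subsequence, $X_n(n\,\cdot)$ converges to a translate of $(\Psi\otimes\Phi)X_\infty$, for some $\Psi,\Phi$ with nonnegative determinants. If both are invertible, this is a Lorentz similar image of $X_\infty$. Otherwise one of them has rank at most one, and the image lies in a totally isotropic plane.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADMPS1} N.~C.~Affolter, F.~Dellinger, C.~M\"uller, D.~Polly, N.~Smeenk. Discrete Lorentz surfaces and s-embeddings I: isothermic surfaces. \emph{J. Geom. Phys.} 213 (2025), 105482.
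\bibitem{ADMPS2} N.~C.~Affolter, F.~Dellinger, C.~M\"uller, D.~Polly, N.~Smeenk. Discrete Lorentz surfaces and s-embeddings II: maximal surfaces. arXiv:2411.19055.
\bibitem{BLR} M.~Basok, B.~Laslier, M.~Russkikh. T-embeddings as stationary measures on T-graphs. arXiv:2610.24180.
\bibitem{BNR1} T.~Berggren, M.~Nicoletti, M.~Russkikh. Perfect t-embeddings of uniformly weighted Aztec diamonds and tower graphs. arXiv:2303.10045.
\bibitem{BNR2} T.~Berggren, M.~Nicoletti, M.~Russkikh. Perfect t-embeddings and lozenge tilings. arXiv:2408.05441.
\bibitem{BNR3} T.~Berggren, M.~Nicoletti, M.~Russkikh. Perfect t-embeddings of doubly periodic Aztec diamonds. arXiv:2508.04938.
\bibitem{Chelkak} D.~Chelkak. Ising model and s-embeddings of planar graphs. arXiv:2006.14559.
\bibitem{CLR1} D.~Chelkak, B.~Laslier, M.~Russkikh. Dimer model and holomorphic functions on t-embeddings of planar graphs. arXiv:2001.11871.
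\bibitem{CLR2} D.~Chelkak, B.~Laslier, M.~Russkikh. Bipartite dimer model: perfect t-embeddings and Lorentz-minimal surfaces. arXiv:2109.06272.
\bibitem{CR} D.~Chelkak, S.~Ramassamy. Fluctuations in the Aztec diamonds via a space-like maximal surface in Minkowski 3-space. arXiv:2002.07540.
\bibitem{CKP} H.~Cohn, R.~Kenyon, J.~Propp. A variational principle for domino tilings. \emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem{DSS} D.~De~Silva, O.~Savin. Minimizers of convex functionals arising in random surfaces. \emph{Duke Math. J.} 151 (2010).
\bibitem{Gal} P.~Galashin. Amplituhedra and origami, I: tree level. arXiv:2410.09574.
\bibitem{Huang} J.~Huang. Height fluctuation for lozenge tilings of polygons. arXiv:2609.04789.
\bibitem{KV} D.~Keating, H.~T.~Vu. Perfect t-embeddings of uniformly weighted generalized tower graphs. arXiv:2509.18791.
\bibitem{Ken02} R.~Kenyon. The Laplacian and Dirac operators on critical planar graphs. \emph{Invent. Math.} 150 (2002).
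\bibitem{Ken08} R.~Kenyon. Height fluctuations in the honeycomb dimer model. \emph{Comm. Math. Phys.} 281 (2008).
\bibitem{KLRR} R.~Kenyon, W.~Y.~Lam, S.~Ramassamy, M.~Russkikh. Dimers and circle patterns. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).
\bibitem{KO} R.~Kenyon, A.~Okounkov. Limit shapes and the complex Burgers equation. \emph{Acta Math.} 199 (2007).
\bibitem{KOS} R.~Kenyon, A.~Okounkov, S.~Sheffield. Dimers and amoebae. \emph{Ann. of Math.} 163 (2006).
\bibitem{KS} R.~Kenyon, S.~Sheffield. Dimers, tilings and trees. \emph{J. Combin. Theory Ser. B} 92 (2004).
\bibitem{Kuch} N.~Kuchumov. Limit shapes for the dimer model. arXiv:1712.08396.
\bibitem{Minty} G.~J.~Minty. Monotone (nonlinear) operators in Hilbert space. \emph{Duke Math. J.} 29 (1962).
\bibitem{RS} B.~Rodin, D.~Sullivan. The convergence of circle packings to the Riemann mapping. \emph{J. Differential Geom.} 26 (1987).
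\bibitem{Savin} O.~Savin. Small perturbation solutions for elliptic equations. \emph{Comm. Partial Differential Equations} 32 (2007).
\bibitem{Serrin} J.~Serrin. On the Harnack inequality for linear elliptic equations. \emph{J. Analyse Math.} 4 (1956).
\bibitem{Zalcman} L.~Zalcman. A heuristic principle in complex function theory. \emph{Amer. Math. Monthly} 82 (1975).
\end{thebibliography}

\end{document}
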